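\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Erw}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\bt}{\mathbf t}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ent}{Ent}

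\title{Equidistribution and escape of mass for random walks\\ on homogeneous spaces in the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X=G/\Lambda$ be the quotient of a semisimple Lie group by an irreducible lattice. We study random walks on $X$ driven by upper triangular matrices, or by similarities, in the critical case where the diagonal part has no drift. Uniformly in the starting point, the law at time $n$ is shown to be asymptotic to a multiple of the Haar measure, the factor being an explicit probability for Brownian motion. The walk equidistributes if and only if its starting point satisfies a Diophantine condition, yet from every starting point almost every trajectory is dense. On $\SL_2(\R)/\SL_2(\Z)$, the walk started at $\Z^2$ loses exactly half of its mass, and the time it spends away from the cusp follows the arcsine law.
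\end{abstract}

\section{Introduction}

Let $g_1,g_2,\ldots$ be i.i.d.\ random elements, with common law $\mu$, of a connected semisimple group $G\subset\SL_d(\R)$ without compact factors. Let $X=G/\Lambda$ be the quotient by an irreducible lattice, and $m_X$ its invariant probability measure. This article determines the limiting behaviour of the Markov chain
\begin{equation}
x_n:=\Pi_nx,\qquad \Pi_n:=g_n\cdots g_1,\qquad x\in X,
\end{equation}
when $\mu$ lives on a group of triangular type and has no drift.

To describe these groups, fix a Cartan decomposition $\fg=\mathfrak k\oplus\mathfrak p$ with maximal compact subgroup $K$, an abelian subspace $\fa\subset\mathfrak p$, and an element $t_0\in\fa$ with a nonzero component in each simple ideal of $\fg$. Let $\fu$ be the sum of the eigenspaces of $\operatorname{ad}t_0$ with positive eigenvalue, and $\fu=\bigoplus_\alpha\fu_\alpha$ its decomposition into weight spaces of $\fa$. With $U:=\exp\fu$, $A:=\exp\fa$ and $M$ the centralizer of $\fa$ in $K$, put
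\[
R:=UMA,\qquad \tau(ume^t):=t,\qquad S_n:=\tau(\Pi_n)=\sum_{k=1}^n\tau(g_k).
\]
If $\fa$ is maximal and $t_0$ is regular, then $R$ is a minimal parabolic subgroup, for instance the upper triangular group in $\SL_d(\R)$. The case $\dim\fa=1$ includes the subgroup of $\SL_d(\R)$ that acts on $\R^{d-1}$ by similarities. Writing $\Gamma$ for the group generated by $\supp\mu$, we always assume that
\begin{gather}
\Gamma\subset R,\quad \tau(\Gamma)\text{ spans }\fa,\quad\text{the Zariski closure of $\Gamma$ contains }U,\label{A1}\\
\Erw\log^p\|g_1\|<\infty\quad\text{for some }p>2,\label{A2}\\
\Erw\,\tau(g_1)=0.\label{A3}
\end{gather}
No density, aperiodicity or arithmetic condition is imposed on $\mu$.

We call \eqref{A3} the \emph{critical case}. It holds for every symmetric $\mu$, and it makes all Lyapunov exponents vanish. It separates two regimes. If the drift is a negative multiple of $t_0$, the walk stays close to the diagonal orbit $e^{S_n}x$ and inherits its lack of rigidity. If the drift is a positive multiple of $t_0$, or more generally lies in the expanding cone, the walk equidistributes from every starting point. This was proved pathwise by Simmons and Weiss \cite{SW} and by Prohaska, Sert and Shi \cite{PSS}. For similarities, B\'enard, He and Zhang \cite{BHZ1,BHZ2} obtained convergence in law at an exponential rate.

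Those results, like the theory for semisimple Zariski closure \cite{EM,BQ1,BQ2,BS}, use expansion to push the walk out of the cusps. For unipotent walks, which have no expansion, Breuillard \cite{Br} and B\'enard and Breuillard \cite{BB} derived equidistribution from a local limit theorem and Ratner's theory. A critical walk has no expansion on average, but its fluctuations are of size $e^{\sqrt n}$ rather than polynomial, so neither approach applies. To our knowledge this case has remained open, even for finitely supported walks on $\SL_2(\R)/\SL_2(\Z)$. It is settled by Theorems \ref{thm1} and \ref{thm2}, for which we need some more notation.

The cusps of $X$ are described by a representation $V$ of $G$ without nonzero fixed vectors, together with discrete sets $\cD(x)\subset V\setminus\{0\}$ satisfying $\cD(gx)=g\cD(x)$. For $X=\SL_d(\R)/\SL_d(\Z)$ one takes $V=\bigoplus_{0<i<d}\bigwedge^i\R^d$, and $\cD(x)$ consists of the vectors that represent the proper nonzero primitive subgroups of the lattice $x$. The general construction is recalled in Lemma \ref{lem:cusp}. The \emph{height}
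\[
h(x):=\max\Big(0,\ \sup_{v\in\cD(x)}\log\frac1{\|v\|}\Big)
\]
is a proper function on $X$. For a continuous path $w:[0,T]\to\fa$ with $w(0)=0$, define
\begin{equation}\label{defN}
N_w(v):=\max\ \big\|e^{w(T)}Z_r\cdots Z_1v\big\|\exp\Big(-\sum_{i=1}^r\alpha_i(w(s_i))\Big).
\end{equation}
The maximum is over $r\ge0$, times $0\le s_1\le\dots\le s_r\le T$, weights $\alpha_i$, and elements $Z_i\in\fu_{\alpha_i}$ of norm at most one. This is a last passage functional, akin to those in \cite{BBO}. For $\SL_2(\R)$ and $w=\diag(\omega/2,-\omega/2)$, it is comparable to $e^{\omega(T)/2}\max(|v_1|,e^{-\min\omega}|v_2|)$. Finally, let $W=(W_s)_{0\le s\le1}$ be Brownian motion in $\fa$ with the covariance of $\tau(g_1)$, which is nondegenerate, and put
\[
F_x(w):=\inf_{v\in\cD(x)}\log N_w(v),\qquad p_n(x):=\Prob\big(F_x(\sqrt n\,W)>0\big).
\]
If $X$ is compact, then $\cD(x)=\emptyset$ and $p_n\equiv1$.

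\begin{Theorem}\label{thm1}
Assume \eqref{A1}--\eqref{A3}. Then, for every $f\in C_c(X)$,
\[
\lim_{n\to\infty}\ \sup_{x\in X}\ \big|\Erw f(\Pi_nx)-p_n(x)\,m_X(f)\big|=0.
\]
\end{Theorem}

The next result says when no mass is lost. Let $\fa^-$ be the cone of all $t\in\fa$ such that $\alpha(t)\le0$ for every weight $\alpha$ of $\fu$. Let $\theta(t):=\min_\chi\chi(t)$, where $\chi$ runs through the weights of $\fa$ on the space $V^U$ of $U$-fixed vectors. The open cone $\{\theta>0\}$ contains $t_0$, see Lemma \ref{lem:F}.

\begin{Theorem}\label{thm2}
Assume \eqref{A1}--\eqref{A3} and let $x\in X$.
\begin{itemize}
\item[(a)] $\liminf_{n\to\infty}p_n(x)\ge p_*:=\Prob(\theta(W_1)>0)>0$.
\item[(b)] If $\dim\fa=1$ or $R$ is a minimal parabolic subgroup, then $\mu^{*n}*\delta_x\to m_X$ if and only if
\begin{equation}\label{Dio}
h(e^tx)=o(\|t\|)\quad\text{as }t\to\infty\text{ in }\fa^-.
\end{equation}
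\item[(c)] For general $R$, Condition \eqref{Dio} is necessary for $\mu^{*n}*\delta_x\to m_X$. The same condition with $\fa$ in place of $\fa^-$ is sufficient, and it holds for $m_X$-almost every $x$.
\end{itemize}
\end{Theorem}

Although mass may escape, individual trajectories always come back.

\begin{Theorem}\label{thm3}
Assume \eqref{A1}--\eqref{A3} and let $x\in X$. Then $(x_n)_{n\ge0}$ is almost surely dense in $X$. Moreover, with $S^{[k]}$ denoting the linear interpolation of $S_0,\ldots,S_k$,
\[
\frac1n\sum_{k=1}^n\Big(f(x_k)-\1_{\{F_x(S^{[k]})>0\}}\,m_X(f)\Big)\ \longrightarrow\ 0
\]
in probability for every $f\in C_c(X)$.
\end{Theorem}

On the space of lattices these statements become explicit. Limits of measures are vague limits throughout.

\begin{Cor}\label{cor}
Let $X=\SL_d(\R)/\SL_d(\Z)$ and assume \eqref{A1}--\eqref{A3}.
\begin{itemize}
\item[(a)] Let $R$ be the upper triangular group and write $W_1=\diag(\xi_1,\ldots,\xi_d)$. Then
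\[
\mu^{*n}*\delta_{\Z^d}\ \longrightarrow\ \Prob(\xi_1+\dots+\xi_i>0\text{ for }1\le i<d)\cdot m_X.
\]
The factor equals $1/d$ if the covariance is invariant under permutations of the coordinates.
\item[(b)] Let $d=d_1+d_2$, $t_0=\diag(d_2I_{d_1},-d_1I_{d_2})$ and $\fa=\R t_0$. Then $\mu^{*n}*\delta_{\Z^d}\to\frac12m_X$. The empirical measures of the walk started at $\Z^d$ converge in law to $\zeta m_X$, where $\zeta$ has the arcsine distribution.
\item[(c)] In the setting of (b), let $\Xi$ be a real $d_2\times d_1$ matrix and $x=\{(q,\Xi q+q'):q\in\Z^{d_1},\,q'\in\Z^{d_2}\}$. Then $\mu^{*n}*\delta_x\to m_X$ if and only if $\Xi$ is not very well approximable.
\end{itemize}
\end{Cor}

\begin{Rem}
For an example, let $\mu$ be uniform on $\diag(2,\frac12)$, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and their inverses. Started at the lattice attached to a real number $\Xi$, the walk equidistributes precisely when $\Xi$ is irrational with irrationality exponent $2$. By Roth's theorem, this includes all algebraic irrationals. Such a dependence on the starting point does not occur in \cite{SW,PSS,BHZ1,BHZ2}, where mass never escapes. Unlike \cite{BHZ1,BHZ2}, we obtain no rate of convergence, and we do not claim that \eqref{A2} is optimal.
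\end{Rem}

The theorems are proved in Section \ref{sec:proofs}. Sections \ref{sec:shuffle} and \ref{sec:nondiv} show that the height of $x_n$ is at most $n^\beta$, for some $\beta<\frac12$, unless $F_x$ is negative. They combine a martingale form of the flag argument of Kleinbock and Margulis \cite{KM98} with random rearrangement of the increments, a device used on nilpotent groups in \cite{DH,BB}. Section \ref{sec:tight} improves this bound to tightness by inspecting the walk only at epochs from which its abelian part moves in an expanding direction. This is a multidimensional, time-reversed form of the ladder epoch method for critical random difference equations \cite{El,BBE,AI}. As in \cite{AI}, the gain at such epochs is weighed against the loss incurred between them. Section \ref{sec:inv} identifies the limits by an entropy argument in the tradition of \cite{KV,Le}.

\section{Background and prerequisites}

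The letters $C,c$ denote positive constants that may change from line to line. They never depend on the starting point, the time or the path.

A real function $\varphi$ on a lattice-ordered set is \emph{submodular} if $\varphi(\Delta\wedge\Delta')+\varphi(\Delta\vee\Delta')\le\varphi(\Delta)+\varphi(\Delta')$ for all $\Delta,\Delta'$. The first lemma collects what we need from reduction theory.

\begin{Lemma}\label{lem:cusp}
There exist a rational representation $E$ of $G$ with finite kernel, a Euclidean structure on $E$ for which $K$ acts orthogonally and $\mathfrak p$ symmetrically, a countable lattice-ordered set $\cL$ of finite length with extreme elements $\hat0,\hat1$, and nonzero vectors $v_\Delta\in E$, $\Delta\in\cL$, with the following properties. Here $V$ is the orthogonal complement of the $G$-fixed vectors in $E$.
\begin{itemize}
\item[(a)] The set $\{\pm v_\Delta\}$ is $\Lambda$-invariant and locally finite, and $v_{\hat0},v_{\hat1}$ are $G$-fixed unit vectors.
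\item[(b)] The map $\Delta\mapsto\log\|gv_\Delta\|$ is submodular for each $g\in G$.
\item[(c)] $\|gv_\Delta\|\ge c$ for all $g\in G$ whenever $v_\Delta\notin V$.
\item[(d)] The height $h$ defined by $\cD(g\Lambda):=\{\pm gv_\Delta:v_\Delta\in V\}$ is proper.
\end{itemize}
\end{Lemma}

\begin{proof}
Take $E=\bigwedge^*\fg$, and let $v_{\hat0},v_{\hat1}$ be unit vectors of degree zero and of top degree. If $X$ is compact, let $\cL=\{\hat0,\hat1\}$.

Suppose that $X$ is noncompact and $G$ has real rank at least two. By the arithmeticity theorem \cite{Ma}, $\Ad\Lambda$ preserves a lattice $\fg_\Z\subset\fg$, which we scale to have covolume one. Let $\cL$ be the set of primitive subgroups of $\fg_\Z$, and $v_\Delta$ the exterior product of a basis of $\Delta$. Then (a) is clear, and (b) is the covolume inequality \cite[Lemma 5.6]{EMM}. By Borel's density theorem, the projection of $E$ onto the $G$-fixed vectors along $V$ is rational. The projection of $v_\Delta$ is therefore zero or of norm at least $c$, which gives (c). The map $g\Lambda\mapsto\Ad(g)\fg_\Z$ is proper \cite[Chapter I]{Ra}, so (d) follows from (c) and Mahler's criterion. For $\SL_d(\R)/\SL_d(\Z)$, $d\ge2$, the same argument applies to $\Z^d\subset\R^d$, and we use that choice.

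Suppose that $X$ is noncompact and $G$ has rank one. By \cite{GR}, the symmetric space $G/K$ contains a $\Lambda$-invariant family of disjoint open horoballs whose complement is compact modulo $\Lambda$. Let $\cL$ consist of $\hat0$, $\hat1$ and these horoballs, which are declared pairwise incomparable. For a horoball $\Delta$, let $v_\Delta$ span the top exterior power of the Lie algebra of its horospherical group. Then $v_\Delta\in V$. After scaling $v_\Delta$, the quantity $\log\|gv_\Delta\|$ is a fixed positive multiple of the signed distance from $g^{-1}K$ to $\partial\Delta$, counted negatively inside $\Delta$. The signed distances to two disjoint horoballs have a nonnegative sum, which is (b). The other properties are immediate.
\end{proof}

Put $|g|:=\log\max(\|g\|_E,\|g^{-1}\|_E)$. This quantity is subadditive, $\Erw|g_1|^p<\infty$, and
\begin{equation}\label{hLip}
h(gx)\le h(x)+|g|.
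\end{equation}
For $g\in R$ we have $|e^{\tau(g)}|\le|g|$, because the eigenvalues of $g$ and $e^{\tau(g)}$ have the same moduli.

Let $\mathfrak B$ be the union of the unit balls of the spaces $\fu_\alpha$. It is invariant under $\Ad M$. A \emph{monomial} is a product of $r\ge0$ elements of $\mathfrak B$, acting on $E$. It vanishes if $r\ge D:=\dim E$, since each factor raises the eigenvalues of $t_0$. The monomials span an algebra $\cA$, which equals the linear span of $U$ in $\operatorname{End}(E)$ and is normalized by $R$. The \emph{cost} of a linear combination is the sum of the moduli of its coefficients. Every $Z\in\cA$ is a combination of monomials of cost at most $C\|Z\|$. For $Z=u-1$ with $u\in U$, monomials of positive length suffice.

The expression maximized in \eqref{defN} can be rewritten as
\begin{equation}\label{word}
\big\|e^{w(T)-w(s_r)}Z_re^{w(s_r)-w(s_{r-1})}\cdots Z_1e^{w(s_1)}v\big\|.
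\end{equation}
Note that $N_w$ does not change if $w$ is reparametrized or extended by a constant piece.

\begin{Lemma}\label{lem:F}
We have $\theta(t_0)>0$. For $x\in X$, paths $w,w'$ on $[0,T]$ and $s\in[0,T]$,
\begin{gather}
F_x(w)\le F_x(w')+C\|w-w'\|_\infty,\qquad F_x(w)\ge-h(e^{w(T)}x),\label{F1}\\
F_x(w)\ge F_x(w|_{[0,s]})+\theta(w(T)-w(s))-C.\label{F2}
\end{gather}
In particular, there is a constant $C_1$ such that
\begin{equation}\label{F3}
F_x(w)\ge\theta(w(T))-h(x)-C_1.
\end{equation}
\end{Lemma}

\begin{proof}
Consider an eigenspace of $t_0$ in $V^U$, with eigenvalue $\lambda$. It is stable under the centralizer of $t_0$. By the Poincar\'e--Birkhoff--Witt theorem, all eigenvalues of $t_0$ on the $\fg$-module that it generates are at most $\lambda$. Their sum is zero. If $\lambda\le0$, then $t_0$ acts trivially on this module, and so does the ideal generated by $t_0$, which is $\fg$. This is impossible in $V$, so $\theta(t_0)>0$.

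The bounds \eqref{F1} follow from \eqref{defN}, the second one by taking $r=0$. Let $\pi$ be the orthogonal projection onto $V^U$, which commutes with $A$. Every nonzero $y\in V$ is sent to a nonzero vector of $V^U$ by some monomial. Hence $\max_Z\|\pi Zy\|\ge c\|y\|$, the maximum being over monomials, and so $\max_Z\|e^tZy\|\ge ce^{\theta(t)}\|y\|$ for all $t\in\fa$. Inserting $Z$ at time $s$ in \eqref{word} gives \eqref{F2}. The case $s=0$ gives \eqref{F3}.
\end{proof}

An \emph{arrangement} of a finite tuple of group elements is their product in some order. Let $\Gamma_0$ be the group generated by all $z^{-1}z'$, where $z,z'$ are two arrangements of one tuple from $\supp\mu$.

\begin{Lemma}\label{lem:Gamma0}
The Zariski closure $H_0$ of $\Gamma_0$ in $G$ is normalized by $\Gamma$ and contains $U$.
\end{Lemma}

\begin{proof}
Appending $\gamma\in\supp\mu$ to a tuple shows that $\gamma^{-1}\Gamma_0\gamma\subset\Gamma_0$. Thus $\gamma^{-1}H_0\gamma\subset H_0$, and equality holds by the descending chain condition. Since $H_0$ contains the commutators of the generators of $\Gamma$, it contains $[\Gamma,\Gamma]$. By \eqref{A1}, it then contains $\gamma u\gamma^{-1}u^{-1}$ for all $\gamma\in\Gamma$ and $u\in U$. The group $\tau(\Gamma)$ contains a lattice of $\fa$, so we may choose $\gamma$ with $\alpha(\tau(\gamma))<0$ for all $\alpha$. Then $\Ad\gamma-1$ is invertible on $\fu$, and these commutators fill a neighbourhood of the identity in $U$.
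\end{proof}

We also need the equidistribution of expanding horospheres \cite[Proposition 2.2.1]{KM96}. It applies because the flow $e^{st_0}$ is mixing on $X$, by Moore's theorem. It states that $\int_U\psi(u)f(e^{st_0}ux)\,du\to m_X(f)$ as $s\to\infty$, for all $x\in X$, $f\in C_c(X)$ and probability densities $\psi\in C_c(U)$. By dominated convergence, every finite $U$-invariant measure $\nu$ on $X$ satisfies
\begin{equation}\label{horo}
e^{st_0}\nu\ \longrightarrow\ \nu(X)\,m_X\quad\text{as }s\to\infty.
\end{equation}

\section{The rearranged walk}\label{sec:shuffle}

Permuting a few consecutive increments does not alter their image under $\tau$. The following lemma shows that it nevertheless produces every unipotent perturbation, in a linear sense.

\begin{Lemma}\label{lem:rich}
There exist $L\ge1$ and $C_0$ such that, with positive probability, the tuple $(g_1,\ldots,g_L)$ is \emph{rich} in the following sense. For each of its arrangements $z$ and each $Z\in\cA$, the operator $Zz$ on $E$ is a linear combination of its arrangements of cost at most $C_0\|Z\|$.
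\end{Lemma}

\begin{proof}
Let $\mathcal H\supset\cA$ be the span of $H_0$ in $\operatorname{End}(E)$. For a tuple $\gamma$ from $\supp\mu$, let $\mathcal S(\gamma)$ be the span of its arrangements. By Lemma \ref{lem:Gamma0}, $\mathcal S(\gamma)\subset\mathcal Hz$ for each arrangement $z$ of $\gamma$.

Choose $\gamma$, of length $L$ say, so that $\dim\mathcal S(\gamma)$ is maximal. Let $y,y'$ be arrangements of another tuple $\gamma'$. Both $y\mathcal S(\gamma)$ and $y'\mathcal S(\gamma)$ lie in $\mathcal S(\gamma',\gamma)$, and they equal it by maximality. Hence $\mathcal S(\gamma)$ is invariant under left multiplication by $\Gamma_0$, and thus by $H_0$. It follows that $\dim\mathcal S(\gamma)=\dim\mathcal H$. By semicontinuity of the rank, this equality persists in a neighbourhood of $\gamma$ in $(\supp\mu)^L$. For each tuple in this neighbourhood, the span of the arrangements is $\mathcal Hz\supset\cA z$, whichever arrangement $z$ is used. It remains to take $C_0$ large.
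\end{proof}

Given $y_1,\ldots,y_k\in R$, a \emph{word of order $r$} in $(y_j)$ is an operator obtained from $y_k\cdots y_1$ by inserting $r$ elements of $\mathfrak B$ between the factors or at either end. Several elements may be inserted at the same place. For $\bt=(t_1,\ldots,t_k)\in\fa^k$ and $v\in E$, let $N_\bt(v)$ be the largest norm of the image of $v$ under a word in $(e^{t_j})$. This is the discrete version of \eqref{word}. It satisfies
\begin{equation}\label{Ninv}
N_\bt(mv)=N_\bt(v),\qquad N_\bt(Zv)\le C\|Z\|N_\bt(v)\qquad(m\in M,\ Z\in\cA).
\end{equation}

\begin{Lemma}\label{lem:words}
Let $\bt\in\fa^k$, $v\in E$ and $\ell\ge1+\log(k+1)$. Call $(y_1,\ldots,y_k)\in R^k$ \emph{admissible} if $\tau(y_j)=t_j$ and $|y_j|\le\ell$ for all $j$.
\begin{itemize}
\item[(a)] Every word in an admissible sequence maps $v$ to a vector of norm at most $e^{C\ell}N_\bt(v)$.
\item[(b)] There is a set $J$ of at most $D$ indices, depending only on $\bt,v,\ell$, with the following property. For every admissible sequence there are $Z_j\in\cA$, with $\|Z_j\|\le e^{C\ell}$ and $Z_j=1$ for $j\notin J$, such that
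\[
\|Z_ky_k\cdots Z_1y_1v\|\ge e^{-C\ell}N_\bt(v).
\]
\end{itemize}
\end{Lemma}

\begin{proof}
The case $k=0$ is trivial. Let $n_r$ be the largest norm of the image of $v$ under a word of order $r$ in $(e^{t_j})$. Then $N_\bt(v)=\max_{r<D}n_r$. Write $y_j=u_jm_je^{t_j}$. In a word in $(m_je^{t_j})$, all the $m_j$ can be moved to the left, at the price of conjugating the inserted elements by elements of $M$. For fixed places of insertion, the largest norm of the image of $v$ is therefore the same for $(m_je^{t_j})$ as for $(e^{t_j})$.

Now expand $u_j=1+(u_j-1)$ in a word of order $r$ in $(y_j)$. Terms with $D$ or more factors $u_j-1$ vanish, so at most $(k+1)^D$ terms remain. Also $\|u_j-1\|\le2e^{2\ell}$. Hence the word differs from the corresponding word in $(m_je^{t_j})$ by a combination of words of order greater than $r$ in $(m_je^{t_j})$. The cost of this combination is at most $B:=e^{C\ell}$, for a suitable $C$. This proves (a).

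For (b), choose $r$ so as to maximize $(2B)^rn_r$. Then $n_r\ge(2B)^{-D}N_\bt(v)$, and $Bn_{r'}\le n_r/2$ for all $r'>r$. Fix the places of insertion of a word that attains $n_r$. By the preceding paragraphs, every admissible sequence has a word with these places of insertion that maps $v$ to a vector of norm at least $n_r/2$. After conjugating any insertions at the right end through $y_1$, this word has the required form.
\end{proof}

\section{A nondivergence result}\label{sec:nondiv}

In this section and the next, $X$ is noncompact. We begin with a martingale form of the flag argument in \cite{KM98}.

\begin{Lemma}\label{lem:flag}
Let $\lambda$ be the length of $\cL$. Let $\varphi_0,\ldots,\varphi_k$ be random submodular functions on $\cL$ that vanish at $\hat0$ and $\hat1$ and are adapted to a filtration $(\cF_j)$. Suppose that there are $b,s,\eta>0$ such that, for all $j$ and $\Delta$,
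\[
\varphi_0(\Delta)\ge-b,\qquad\varphi_{j}(\Delta)\ge\varphi_{j-1}(\Delta)-b,\qquad\Prob\big(|\varphi_k(\Delta)-\varphi_j(\Delta)|>s\mid\cF_j\big)\le\eta.
\]
Then $\inf_\cL\varphi_k\ge-\lambda(b+2s)$ with probability at least $1-\lambda\eta$.
\end{Lemma}

\begin{proof}
Enumerate $\cL$, and build a chain starting from $\{\hat0,\hat1\}$. At each time $j=0,\ldots,k$, repeat the following step as long as possible: add the first $\Delta$ outside the chain that is comparable with all its members and has $\varphi_j(\Delta)<0$.

An element added at time $j\ge1$ was not eligible at the end of time $j-1$, so $\varphi_{j-1}(\Delta)\ge0$. Hence every element added at a time $j\ge0$ has $-b\le\varphi_j(\Delta)<0$. Fewer than $\lambda$ elements are added. The event that the $i$-th of them equals $\Delta$ and is added at time $j$ belongs to $\cF_j$. With probability at least $1-\lambda\eta$, the final chain $\hat0=\Delta_0<\dots<\Delta_r=\hat1$ thus satisfies
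\[
-b-s\le\varphi_k(\Delta_i)\le s\quad\text{for all }i.
\]
By construction, $\varphi_k\ge0$ at every other element that is comparable with the whole chain.

Let $\Delta\in\cL$ be arbitrary. The element $(\Delta\wedge\Delta_i)\vee\Delta_{i-1}$ lies between $\Delta_{i-1}$ and $\Delta_i$. Submodularity, applied to $\Delta\wedge\Delta_i$ and $\Delta_{i-1}$, therefore gives
\[
\varphi_k(\Delta\wedge\Delta_i)-\varphi_k(\Delta\wedge\Delta_{i-1})\ge\varphi_k\big((\Delta\wedge\Delta_i)\vee\Delta_{i-1}\big)-\varphi_k(\Delta_{i-1})\ge-b-2s.
\]
Summation over $i$ completes the proof.
\end{proof}

\begin{Prop}\label{prop:nondiv}
There exists $\beta\in(0,\frac12)$ such that, for all $n\ge1$ and $x\in X$,
\begin{gather}
\Prob\big(F_x(S^{[n]})\ge0,\ h(x_n)>n^\beta\big)\le Cn^{-c},\label{up}\\
\Prob\big(h(x_n)<-F_x(S^{[n]})-n^\beta\big)\le Cn^{-c}.\label{low}
\end{gather}
\end{Prop}

\begin{proof}
Choose $\delta>0$ with $\beta:=1/p+4\delta<\frac12$. We may assume that $n$ is large.

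\emph{Step 1: conditioning.} Divide $\{1,\ldots,n\}$ into consecutive blocks of length $L$, leaving fewer than $L$ indices over. Group the blocks into $k$ consecutive segments of $\lceil n^\delta\rceil$ blocks each, and add whatever remains to the last segment. We generate $g_1,\ldots,g_n$ by drawing an i.i.d.\ sample from $\mu$ and then applying an independent uniform permutation within each block. This does not change their joint law.

By Lemma \ref{lem:rich} and \eqref{A2}, the following holds outside an event of probability $Cn^{-c}$: every segment contains a rich block, and $\max_i|g_i|\le n^{1/p+\delta}$. These properties do not depend on the permutations. We fix a sample that has them and mark one rich block in each segment. From now on only the permutations are random.

Let $Y_j$ be the product over the $j$-th segment, so that $\Pi_n=Y_k\cdots Y_1$. Let $\cF_j$ be generated by the permutations in the first $j$ segments. The $t_j:=\tau(Y_j)$ are deterministic, and the sum of the $|g_i|$ over any segment is at most $\ell:=4Ln^{1/p+2\delta}$. For $v\in E\setminus\{0\}$ and $0\le j\le k$, put
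\[
\psi_j=\psi_j(v):=\log N_{(t_{j+1},\ldots,t_k)}(Y_j\cdots Y_1v).
\]
Then
\begin{equation}\label{ends}
\big|\psi_k-\log\|\Pi_nv\|\big|\le C,\qquad\big|\psi_0-\log N_{S^{[n]}}(v)\big|\le C\ell.
\end{equation}
For the second bound, move each time $s_i$ in \eqref{defN} back to the beginning of its segment.

\emph{Step 2: three estimates.} We claim that, for a constant $C_2$ and $c_2:=(L!)^{-D}$,
\begin{equation}\label{three}
\psi_i\le\psi_j+C_2\ell\ \ (i\ge j),\qquad\psi_j\ge\psi_{j-1}-C_2\ell,\qquad\Prob(\psi_k\ge\psi_j-C_2\ell\mid\cF_j)\ge c_2.
\end{equation}
The first estimate is Lemma \ref{lem:words}(a) for the sequence $(Y_{j+1},\ldots,Y_i,e^{t_{i+1}},\ldots,e^{t_k})$.

For the second, write $Y_j=ume^{t_j}$. A word in $(e^{t_j},\ldots,e^{t_k})$ is a word in $(e^{t_{j+1}},\ldots,e^{t_k})$ multiplied on the right by $e^{t_j}Z$, for some monomial $Z$. Now $e^{t_j}Z=Z'm^{-1}Y_j$, where $Z':=e^{t_j}Ze^{-t_j}m^{-1}u^{-1}m\in\cA$ has norm at most $e^{C\ell}$. The estimate follows from \eqref{Ninv}.

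For the third, apply Lemma \ref{lem:words}(b) to $(t_{j+1},\ldots,t_k)$ and $v':=Y_j\cdots Y_1v$. The resulting set $J$ is $\cF_j$-measurable. Condition on all permutations except those of the marked blocks in the segments $i\in J$. At most $(L!)^D$ equally likely outcomes remain. Let $(y_i)_{i>j}$ be the values of $(Y_i)_{i>j}$ for one of them, and take the $Z_i$ given by the lemma. For $i\in J$, write $y_i=y_i'z_iy_i''$, where $z_i$ is the product over the marked block. Then
\[
Z_iy_i=y_i'(Z_i'z_i)y_i'',\qquad Z_i':=(y_i')^{-1}Z_iy_i'\in\cA,\qquad\|Z_i'\|\le e^{C\ell}.
\]
By richness and multilinearity, $Z_ky_k\cdots Z_{j+1}y_{j+1}v'$ is a combination, of cost at most $e^{C\ell}$, of the values of $\Pi_nv$ on the remaining outcomes. One of these values thus has norm at least $e^{\psi_j-C\ell}$, as claimed.

\emph{Step 3: exponential tails.} We iterate \eqref{three} as in the John--Nirenberg inequality. Put $\sigma_0:=j$, and let $\sigma_{a+1}$ be the first $i>\sigma_a$ with $\psi_i<\psi_{\sigma_a}-2C_2\ell$. If such an $i$ exists, then $\psi_k<\psi_{\sigma_a}-C_2\ell$ by the first estimate. Given $\cF_{\sigma_a}$, this has probability at most $1-c_2$ by the third. The second gives $\psi_{\sigma_{a+1}}\ge\psi_{\sigma_a}-3C_2\ell$. Hence
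\[
\Prob(\psi_k<\psi_j-3rC_2\ell\mid\cF_j)\le(1-c_2)^r,\qquad r=1,2,\ldots
\]
Consequently, $\varphi_j(v):=\Erw(\log\|\Pi_nv\|\mid\cF_j)$ differs from $\psi_j(v)$ by at most $C\ell$, and
\begin{equation}\label{phi}
|\varphi_j(v)-\varphi_{j-1}(v)|\le C\ell,\qquad\Prob\big(|\varphi_k(v)-\varphi_j(v)|>r\ell\mid\cF_j\big)\le Ce^{-cr}\quad(r>0).
\end{equation}

\emph{Step 4: conclusion.} Write $x=g\Lambda$. Conditional expectation preserves submodularity, so the functions $\Delta\mapsto\varphi_j(gv_\Delta)$ are submodular. They vanish at $\hat0$ and $\hat1$. Suppose that $F_x(S^{[n]})\ge0$ for at least one outcome of the permutations. Then $\varphi_0(gv_\Delta)\ge-C\ell$ for all $\Delta$, by \eqref{ends} if $v_\Delta\in V$ and by Lemma \ref{lem:cusp}(c) otherwise. In view of \eqref{phi}, Lemma \ref{lem:flag} applies with $b=C\ell$, $s=n^\delta\ell$ and $\eta=C\exp(-cn^\delta)$. It shows that $h(x_n)\le Cn^\delta\ell\le n^\beta$ with probability at least $1-C\eta$. This proves \eqref{up}.

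Finally, \eqref{ends} and \eqref{three} give $\log\|\Pi_nv\|\le\log N_{S^{[n]}}(v)+C\ell$ for all $v$. Thus $h(x_n)\ge-F_x(S^{[n]})-C\ell$, which proves \eqref{low}.
\end{proof}

\section{A tightness lemma}\label{sec:tight}

By \eqref{F3} and \eqref{up}, a stretch of $n$ steps whose total increment lies deep in the cone $\{\theta>0\}$ reduces the height from order $\sqrt n$ to $n^\beta$. We use this repeatedly, on shorter and shorter stretches that approach the terminal time.

\begin{Lemma}\label{lem:tight}
For every $\varepsilon>0$ there exists $B<\infty$ such that
\[
\limsup_{n\to\infty}\ \sup_{x\in X}\ \Prob\big(F_x(S^{[n]})\ge\varepsilon\sqrt n,\ h(x_n)>B\big)\le\varepsilon.
\]
\end{Lemma}

\begin{proof}
Fix $\kappa\in(0,1)$ with $\kappa^2>2\beta$. For $0\le i\le I:=\lfloor\log_2n\rfloor$, put $n_i:=n-2^i$ and $\widehat S_i:=S_n-S_{n_i}$. Call $i$ \emph{favourable} if $\theta(\widehat S_i)\ge2^{i/2}$. Let $i_0$ be large, and consider the following events.
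\begin{itemize}
\item[(E1)] $\|\widehat S_i\|\le i2^{i/2}$ whenever $\kappa^2i_0\le i\le I$.
\item[(E2)] For $i_0\le j\le I$, the interval $[\kappa^2j,\kappa j]$ contains a favourable index.
\item[(E3)] For $i_0\le j\le I$ and $i<j$: if $h(x_{n_j})\le\theta(\widehat S_j-\widehat S_i)-C_1$, then $h(x_{n_i})\le2^{\beta j}$.
\item[(E4)] If $F_x(S^{[n]})\ge\varepsilon\sqrt n$, then $h(x_{n_i})\le n^\beta$ for all $i\le\kappa I$.
\end{itemize}

By Chebyshev's inequality, (E1) fails with probability at most $C/i_0$.

For (E2), fix $j$ and put $q:=\lceil2\log_2j\rceil$. There are at least $cj/\log j$ multiples $i$ of $q$ with $[i-q,i]\subset[\kappa^2j,\kappa j]$, and the corresponding differences $\widehat S_i-\widehat S_{i-q}$ are independent. On (E1) we have $\|\widehat S_{i-q}\|\le2^{i/2}$. Hence $i$ is favourable as soon as
\[
\theta(\widehat S_i-\widehat S_{i-q})>(1+\operatorname{Lip}\theta)\,2^{i/2}.
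\]
This has probability at least $c$, by the central limit theorem and because $\theta(t_0)>0$. So the probability that (E1) holds and (E2) fails is at most $\sum_{j\ge i_0}e^{-cj/\log j}$.

For (E3), apply \eqref{F3} and \eqref{up} to the walk that starts at $x_{n_j}$ and runs for $2^j-2^i$ steps. Its total increment is $\widehat S_j-\widehat S_i$. By the Markov property, (E3) fails with probability at most $C\sum_{j\ge i_0}j2^{-cj}$.

For (E4), note that \eqref{F1} gives
\[
F_x(S^{[n_i]})\ge F_x(S^{[n]})-C\max_{r\le n^\kappa}\|S_n-S_{n-r}\|\qquad(i\le\kappa I).
\]
The maximum is $o(\sqrt n)$ in probability. By \eqref{up}, (E4) fails with probability at most $o(1)+CIn^{-c}$.

All these bounds are uniform in $x$. We may thus fix $i_0$ so that, for large $n$, the four events hold together with probability at least $1-\varepsilon/2$. Assume that they hold and that $F_x(S^{[n]})\ge\varepsilon\sqrt n$. Call $i$ \emph{safe} if it is favourable and $h(x_{n_i})\le2^{i/2-1}$. By (E2), (E4) and $\kappa^2>2\beta$, the interval $[\kappa^2I,\kappa I]$ contains a safe index. Let $j\ge i_0$ be safe, and choose a favourable $i\in[\kappa^2j,\kappa j]$. If $i_0$ is large enough, (E1) gives
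\[
\theta(\widehat S_j-\widehat S_i)-C_1\ge2^{j/2}-Cj2^{\kappa j/2}-C_1\ge2^{j/2-1}\ge h(x_{n_j}).
\]
Then (E3) gives $h(x_{n_i})\le2^{\beta j}\le2^{i/2-1}$, so $i$ is safe as well. By descent, some $i<i_0$ is safe, and \eqref{hLip} yields
\[
h(x_n)\le2^{i_0/2}+\sum_{n-2^{i_0}<r\le n}|g_r|.
\]
The law of the right-hand side depends neither on $n$ nor on $x$, and the lemma follows.
\end{proof}

It remains to show that the borderline values of $F_x$ are negligible.

\begin{Lemma}\label{lem:border}
We have
\begin{gather*}
\lim_{\varepsilon\downarrow0}\ \limsup_{n\to\infty}\ \sup_{x\in X}\ \Prob\big(|F_x(S^{[n]})|\le\varepsilon\sqrt n\big)=0,\\
\lim_{n\to\infty}\ \sup_{x\in X}\ \big|\Prob(F_x(S^{[n]})>0)-p_n(x)\big|=0.
\end{gather*}
\end{Lemma}

\begin{proof}
Take any $n_j\to\infty$ and $z_j\in X$. By \eqref{F1}, the functionals $\Phi_j(w):=n_j^{-1/2}F_{z_j}(\sqrt{n_j}\,w)$ are uniformly Lipschitz on the separable space of paths on $[0,1]$. Along a subsequence, they converge uniformly on compact sets to a limit $\Phi$, which is either Lipschitz or identically $\pm\infty$. By Donsker's theorem, both $\Phi_j(W)$ and $n_j^{-1/2}F_{z_j}(S^{[n_j]})$ then converge in law to $\Phi(W)$. It therefore suffices to prove that $\Prob(\Phi(W)=0)=0$ when $\Phi$ is finite.

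Let $W^s$ be the path $W$ stopped at time $s<1$, and put $\delta:=\sqrt{1-s}$. From \eqref{F2} and \eqref{F1},
\[
\theta(W_1-W_s)\le\Phi(W)-\Phi(W^s)\le C\|W-W^s\|_\infty.
\]
If $\Phi(W^s)\ge-\delta$, then the event $\theta(W_1-W_s)>\delta$ forces $\Phi(W)>0$. If $\Phi(W^s)<-\delta$, then the event $C\|W-W^s\|_\infty<\delta$ forces $\Phi(W)<0$. Both events are independent of $W^s$. By scaling, their probabilities are positive and do not depend on $s$. Thus $\Prob(\Phi(W)=0\mid W^s)\le1-c$. As $s\uparrow1$, the left-hand side converges almost surely to $\1_{\{\Phi(W)=0\}}$, which must therefore vanish.
\end{proof}

Lemmas \ref{lem:tight} and \ref{lem:border}, together with \eqref{low} and the properness of $h$, yield the following statement. For every $\varepsilon>0$ there is a compact set $Q\subset X$ such that each $\phi\in C_c(X)$ with $\1_Q\le\phi\le1$ satisfies
\begin{equation}\label{key}
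\limsup_{n\to\infty}\ \sup_{x\in X}\ \Erw\big|\phi(x_n)-\1_{\{F_x(S^{[n]})>0\}}\big|\le\varepsilon.
\end{equation}
For compact $X$, both \eqref{key} and Lemma \ref{lem:border} hold trivially.

\section{An invariance lemma}\label{sec:inv}

That vanishing exponents force stationary measures to be invariant is a well-known principle, see \cite{Le}. Since we do not average over time, we need a version for the convolution powers themselves. Its proof adapts the entropy criterion of \cite{KV}.

\begin{Lemma}\label{lem:inv}
Let $\gamma,\gamma'$ be products of the same number of elements of $\supp\mu$, and let $f\in C_c(X)$. Then
\[
\lim_{n\to\infty}\ \sup_{x\in X}\ \big|\Erw f(\gamma\Pi_nx)-\Erw f(\gamma'\Pi_nx)\big|=0.
\]
\end{Lemma}

\begin{proof}
The supremum is nonincreasing in $n$, as one sees by conditioning on $g_1$. Replacing $\mu$ by a convolution power, we may thus assume that $\gamma,\gamma'\in\supp\mu$. Only \eqref{A2} and \eqref{A3} will be used.

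Give $G$ a right-invariant Riemannian metric. Left multiplication by $g$ is then $e^{C_3|g|}$-Lipschitz, for some constant $C_3>0$. Let $\rho$ be the distance between probability measures on $G$ obtained by testing against $1$-Lipschitz functions bounded by $1$. Convolution on the right does not increase $\rho$, so the sequence
\[
a_n:=\int\rho\big(\delta_g*\mu^{*(n-1)},\mu^{*n}\big)\,\mu(dg)
\]
is nonincreasing. We claim that $a_n\to0$.

Lemma \ref{lem:words}(a) gives
\[
\max_{j\le n}|g_n\cdots g_j|\le C\Big(1+\log n+\max_{j\le n}|g_j|+\max_{j\le n}\|S_j\|\Big),
\]
and the right-hand side is $o(n)$ in probability. Fix $\eta>0$. For large $n$, the set $\{|g|\le\eta n\}$ has an $e^{-2C_3\eta n}$-net with at most $e^{C\eta n}$ points, where $C$ does not depend on $\eta$. Let $\Pi'$ be a measurably chosen point of the net nearest to $\Pi_n$. Its Shannon entropy satisfies $\Ent(\Pi')\le C\eta n$. With probability tending to one, $(g_n\cdots g_{j+1})^{-1}\Pi'$ is within $e^{-C_3\eta n}$ of $\Pi_j$ for all $j\le n$.

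Put $\cG_j:=\sigma(g_j,\ldots,g_n)$, with $\cG_{n+1}$ trivial. The conditional law of $\Pi_j$ is $\delta_{g_j}*\mu^{*(j-1)}$ given $\cG_j$, and it is $\mu^{*j}$ given $\cG_{j+1}$. Up to an error $o(1)$, the quantity $a_j$ is therefore bounded by the expected $\ell^1$-distance between the conditional laws of $\Pi'$ given $\cG_j$ and given $\cG_{j+1}$. By the inequalities of Pinsker and Jensen,
\[
a_n\le a_j\le o(1)+\sqrt{2\big(\Ent(\Pi'\mid\cG_{j+1})-\Ent(\Pi'\mid\cG_j)\big)},
\]
uniformly in $1\le j\le n$. The entropy differences add up to $\Ent(\Pi')$, so one of them is at most $C\eta$. As $\eta$ is arbitrary, the claim follows.

We may assume that $f$ is Lipschitz. The functions $g\mapsto f(gx)$, $x\in X$, are then uniformly Lipschitz. Hence the functions
\[
g\mapsto\sup_x|\Erw f(g\Pi_nx)-\Erw f(\Pi_{n+1}x)|
\]
are equicontinuous, and they tend to zero in $L^1(\mu)$ by the claim. They thus tend to zero at every point of $\supp\mu$.
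\end{proof}

\begin{Prop}\label{prop:Haar}
Let $\nu$ be a finite $\mu$-stationary measure on $X$, or a limit of $\mu^{*n_j}*\delta_{z_j}$ with $n_j\to\infty$ and $z_j\in X$. Then $\nu=\nu(X)\,m_X$.
\end{Prop}

\begin{proof}
Let $H$ be the stabilizer of $\nu$ in $R$, a closed subgroup. In both cases, $H$ contains $\gamma^{-1}\gamma'$ for all $\gamma,\gamma'$ as in Lemma \ref{lem:inv}. In particular $H\supset\Gamma_0$, so the Zariski closure of $H$ contains $U$. By \eqref{A1} and \eqref{A3}, the differences of points of $\tau(\supp\mu)$ span $\fa$. Hence $\tau(H)$ contains a lattice of $\fa$.

Choose $b=u_0l\in H$, with $u_0\in U$ and $l=me^t\in MA$, such that $\alpha(t)<0$ for all $\alpha$. Conjugation by $l$ contracts $U$ exponentially, so the product $u_*:=u_0(lu_0l^{-1})(l^2u_0l^{-2})\cdots$ converges. It satisfies $u_*^{-1}bu_*=l$. Replacing $\nu$ by $u_*^{-1}\nu$, we may assume that $l\in H$. Let $ul'\in H$ with $u\in U$ and $l'\in MA$. Along a sequence $k\to\infty$ with $m^k\to1$, we have $l^kul'l^{-k}\to l'$. Therefore
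\[
H=(H\cap U)(H\cap MA).
\]

Let $U'\subset U$ be the Zariski closure of $H\cap U$. The product of $U'$ with its normalizer in the centralizer of $t_0$ is Zariski closed, contains $H$, and meets $U$ in $U'$. Hence $U'=U$. A closed Zariski dense subgroup of a real unipotent group is cocompact \cite[Theorem 2.1]{Ra}, so $U=(H\cap U)\Omega$ with $\Omega$ compact. Conjugation by $l^k$ preserves $H\cap U$ and shrinks $\Omega$ to the identity. Thus $H\cap U$ is dense in $U$, and so $H\supset U$.

Since $\tau(H)$ contains a lattice, $H$ contains an element $b_se^{st_0}$ for each $s>0$, with $b_s$ in a fixed compact subset of $MA$. Now \eqref{horo} shows that $\nu=b_se^{st_0}\nu\to\nu(X)m_X$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm1}}
Take any $n_j\to\infty$ and $z_j\in X$. After passing to a subsequence, $p_{n_j}(z_j)$ converges to some number $a$. By Proposition \ref{prop:Haar}, we may also assume that $\mu^{*n_j}*\delta_{z_j}\to a'm_X$ for some $a'\in[0,1]$. From \eqref{key} and Lemma \ref{lem:border}, we get $|a'm_X(\phi)-a|\le\varepsilon$ for every $\phi$ as in \eqref{key}. Letting $\phi\uparrow1$ and then $\varepsilon\downarrow0$ gives $a'=a$. As the sequences were arbitrary, the convergence is uniform in $x$.\qed

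\subsection{Proof of Theorem \ref{thm2}}
We may assume that $X$ is noncompact. Part (a) follows from \eqref{F3}. By Theorem \ref{thm1}, the convergence $\mu^{*n}*\delta_x\to m_X$ is equivalent to $p_n(x)\to1$.

\emph{Necessity of \eqref{Dio}.} For the straight path $w(s)=st$ on $[0,1]$ with $t\in\fa^-$, the expression in \eqref{defN} equals
\[
e^{\sum_i(1-s_i)\alpha_i(t)}\|Z_r\cdots Z_1e^tv\|\le C\|e^tv\|.
\]
Thus $F_x(w)\le C-h(e^tx)$ whenever $h(e^tx)>0$. Suppose that $h(e^{t_j}x)\ge\eta\|t_j\|$ for some $\eta>0$ and a sequence $t_j\to\infty$ in $\fa^-$. Put $n_j:=\lceil\|t_j\|^2\rceil$. We may assume that $t_j/\sqrt{n_j}$ converges to some $t$. The event $\sup_s\|W_s-st\|<\varepsilon$ has positive probability for every $\varepsilon>0$. If $\varepsilon$ is small and $j$ is large, it implies $F_x(\sqrt{n_j}\,W)<0$, by \eqref{F1}. Hence $p_{n_j}(x)$ does not tend to $1$.

\emph{Sufficiency.} By Lemma \ref{lem:border} and the central limit theorem, it is enough to prove
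\begin{equation}\label{suff}
F_x(w)\ge-\varepsilon\|w(T)\|-C_{x,\varepsilon}\quad\text{for all paths $w$ and all }\varepsilon>0.
\end{equation}
Write $t:=w(T)$. If $h(e^tx)=o(\|t\|)$ on all of $\fa$, then \eqref{suff} follows from \eqref{F1}. If $\dim\fa=1$ and \eqref{Dio} holds, use \eqref{F1} for $t\in\fa^-$ and \eqref{F3} for $t\notin\fa^-$.

Now let $R$ be minimal parabolic, with opposite parabolic subgroup $R^-$. Among a fixed finite set of representatives in $K$ of the Weyl group, choose $\sigma$ such that $t^-:=\Ad(\sigma^{-1})t\in\fa^-$. The big cell $UR^-$ is open and dense in $G$, so it meets $\sigma UR^-$. Hence there are $u,u'\in U$ and $q\in R^-$, depending only on $\sigma$, with $\sigma^{-1}u=u'q$. Let $v$ be a weight vector of $\fa$. Writing $u$ as a combination of monomials inserted at time $0$, we obtain
\[
N_w(v)\ge c\|e^tuv\|=c\|e^{t^-}u'qv\|\ge c\|e^{t^-}qv\|\ge c\|e^{t^-}v\|.
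\]
The second inequality holds because $e^{t^-}u'e^{-t^-}$ stays in a compact set. The third holds because the component of $qv$ in the weight space of $v$ has norm at least $c\|v\|$. The operators in \eqref{word} map distinct weight spaces into orthogonal subspaces. So $N_w(v)$ dominates the value of $N_w$ at each weight component of $v$, and the bound $N_w(v)\ge c\|e^{t^-}v\|$ extends to all $v\in V$. Therefore $F_x(w)\ge-h(e^{t^-}x)-C$, and \eqref{Dio} implies \eqref{suff}.

\emph{Almost every point.} For fixed $t\in\fa$, the function $x\mapsto h(e^tx)-h(x)$ is bounded. By Birkhoff's theorem, $h(e^{kt}x)/k$ converges almost everywhere. The limit is $0$, because the sequence tends to $0$ in measure. Applying this to a countable dense set of directions and using \eqref{hLip} completes the proof.\qed

\subsection{Proof of Theorem \ref{thm3}}
Let $O\subset X$ be open and nonempty. By Theorems \ref{thm1} and \ref{thm2}(a), the walk visits $O$ with probability at least $p_*m_X(O)$, whatever its starting point. By the Markov property and L\'evy's zero-one law, it visits $O$ infinitely often almost surely. Letting $O$ run through a countable base gives the first assertion.

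Put $\nu_n:=\frac1n\sum_{k=1}^n\delta_{x_k}$. For $f\in C_c(X)$, the function $Pf(y):=\Erw f(g_1y)$ is continuous and vanishes at infinity, and the $f(x_{k+1})-Pf(x_k)$ are bounded martingale differences. Almost surely, every limit point of $(\nu_n)$ is therefore stationary, and hence a multiple of $m_X$ by Proposition \ref{prop:Haar}. For $\phi$ as in \eqref{key} with $m_X(\phi)>1-\varepsilon$, it follows that
\[
\nu_n(f)-\nu_n(\phi)\,\frac{m_X(f)}{m_X(\phi)}\ \longrightarrow\ 0\quad\text{a.s.}
\]
The second assertion now follows from \eqref{key}, upon letting $\varepsilon\downarrow0$.\qed

\subsection{Proof of Corollary \ref{cor}}
In both settings $U$ is normalized by all diagonal matrices, so $V^U$ is spanned by vectors of the form $e_{i_1}\wedge\dots\wedge e_{i_r}$. These belong to $\cD(\Z^d)$, and such a vector $v\in V^U$ of weight $\chi$ has $\log N_w(v)=\chi(w(T))$. Together with \eqref{F3}, this gives
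\begin{equation}\label{rational}
\theta(w(T))-C\le F_{\Z^d}(w)\le\theta(w(T)).
\end{equation}
Hence $p_n(\Z^d)\to p_*$.

In (a), $\theta(W_1)=\min_{i<d}(\xi_1+\dots+\xi_i)$. Since $\xi_1+\dots+\xi_d=0$, almost surely exactly one cyclic shift of $(\xi_i)$ has all its proper partial sums positive. So $p_*=1/d$ when the $\xi_i$ are exchangeable.

In (b), $\theta(st_0)>0$ if and only if $s>0$, so $p_*=\frac12$. By \eqref{rational} and Donsker's theorem, the proportion of $k\le n$ with $F_{\Z^d}(S^{[k]})>0$ converges in law to the time that a real Brownian motion spends above zero during $[0,1]$. Theorem \ref{thm3} and L\'evy's arcsine law now give (b).

For (c), recall that $\Xi$ is very well approximable if, for some $\varepsilon>0$, the inequality $\operatorname{dist}(\Xi q,\Z^{d_2})^{d_2}\le\|q\|^{-d_1-\varepsilon}$ has infinitely many solutions $q\in\Z^{d_1}$. By Dani's correspondence, in the form of \cite[Theorem 8.5]{KM99}, this happens if and only if there is $\eta>0$ such that $e^{-st_0}x$ contains a nonzero vector shorter than $e^{-\eta s}$ for arbitrarily large $s$. By Minkowski's theorem, this is the negation of \eqref{Dio}. The claim thus follows from Theorem \ref{thm2}(b).\qed

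\end{document}
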